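\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\Sreg}{\Sigma_{\mathrm{reg}}}

\title{Quantum limits of sub-Laplacians:\\ invariance laws and concentration at a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colin de Verdi\`ere, Hillairet and Tr\'elat asked which invariance properties are satisfied, on the characteristic cone, by the Quantum Limits (QLs) of a general sub-Laplacian. We give a positive and a negative answer.

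On any closed sub-Riemannian manifold of constant rank, with no symmetry or commutation assumption, every QL disintegrates over an explicit open dense subset of the cone. The pieces are governed either by Hamiltonian drifts or by Newton equations along abnormal curves. On contact and fat manifolds we also obtain a drift law on the whole cone, which rules out atoms.

In the other direction, we construct smooth equiregular sub-Laplacians of step two on a closed four-manifold for which \emph{every} probability measure on a compact set of nearly full volume is a limit of squares of eigenfunctions. In particular, eigenfunctions of a sub-Laplacian can concentrate at a single point.
\end{abstract}

\section{Introduction and main results}

\subsection{Motivation}

High-frequency limits of eigenfunctions of a Riemannian Laplacian are invariant under the geodesic flow. This paper asks what replaces this fact for a sub-Laplacian.

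\subsubsection{Sub-Laplacians}

Let $M$ be a closed connected manifold with a smooth positive density $\mu$, and let $X_1,\dots,X_N$ be smooth vector fields whose iterated brackets span $TM$. The operator
\[ P=-\Delta_{\mathrm{sR}}=\sum_{i=1}^N X_i^*X_i \]
is self-adjoint on $L^2(M,\mu)$, hypoelliptic, and has compact resolvent \cite{Ho67}. Its principal symbol is $g^*=\sum h_{X_i}^2$, where $h_X(q,p)=p(X(q))$. We write $\D=\operatorname{Span}(X_1,\dots,X_N)$ for the distribution and $\Sigma=\D^\perp\setminus 0$ for the characteristic cone. If $U$ is a cone, $SU$ is its quotient by dilations. Projections to $M$ are denoted by $\pi$. Our conventions are $\vec f=\partial_pf\,\partial_q-\partial_qf\,\partial_p$ and $\{f,g\}=\vec fg$. The pseudodifferential notation is recalled in Appendix~\ref{a:pdo}.

\subsubsection{Quantum Limits}

A probability measure $\nu$ on $S^*M$ is a \emph{Quantum Limit} (QL) if there are normalized eigenfunctions $P\varphi_k=\lambda_k\varphi_k$, with $\lambda_k\to+\infty$, such that
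\[ (A\varphi_k,\varphi_k)\longrightarrow\int_{S^*M}\sigma_P(A)\,d\nu\qquad\text{for all }A\in\Psi^0 . \]
Then $|\varphi_k|^2\mu$ converges weakly to $\pi_*\nu$. The space $S^*M$ is the disjoint union of $U^*M=\{g^*=1\}$ and $S\Sigma$. We write $\nu=\nu_0+\nu_\infty$ for the two restrictions, which we do not normalize.

Colin de Verdi\`ere, Hillairet and Tr\'elat \cite[Theorem B and Remark 1.4]{CHT} showed that $\nu_0$ is always invariant under the geodesic flow $\exp(t\vec g^{\,*})$. However, most eigenfunctions contribute only to $\nu_\infty$. They proved that $\nu_\infty$ is invariant under the Reeb flow on contact three-manifolds, and asked for its invariance properties in other geometries. Letrouit \cite{Let} treated products of Heisenberg manifolds, where $\nu_\infty$ is a superposition of measures invariant under a whole simplex of flows. His proof uses operators that commute exactly with $P$.

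We show that such a decomposition holds without commuting operators, and we identify the corresponding dynamics when abnormal curves are present. We then show that, in the presence of abnormal curves, $\nu_\infty$ can be arbitrary over most of $M$.

\subsection{A preliminary result for all sub-Laplacians}\label{s:prelimresult}

Let $\A^n$ be the space of finite sums of operators $CX_{i_1}\cdots X_{i_l}$ with $C\in\Psi^0$ and $l\le n$. Fix a sequence $(\varphi_k)$ with QL $\nu$. We will see that, after one extraction, every $B\in\A^n$ has a complex measure $\varpi_{B,n}$ on $S^*M$ such that
\begin{equation}\label{e:defmom}
\lambda_k^{-n/2}(AB\varphi_k,\varphi_k)\longrightarrow\int_{S^*M}\sigma_P(A)\,d\varpi_{B,n}\qquad\text{for all }A\in\Psi^0 .
\end{equation}
We denote by $\langle B\rangle_n$ the restriction of $\varpi_{B,n}$ to $S\Sigma$. Our positive results rest on the following Rellich-type identities.

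\begin{proposition}\label{p:balance}
Let $n\ge1$ and $B\in\Psi^{n-1}$. If $[P,B]\in\A^n$, then $\langle [P,B]\rangle_n(S\Sigma)=0$.
\end{proposition}

\subsection{Main results}

From now on $\D$ has constant rank, and carries the metric dual to $g^*$. We make no assumption on the step, and we do not assume equiregularity.

\subsubsection{Frequencies and regular covectors}

For $\sigma=(q,p)\in\Sigma$, the \emph{Goh form} is the skew-symmetric form $(X,Y)\mapsto p([X,Y](q))$ on $\D_q$. Let $\K_\sigma$ be its kernel, of dimension $d'$. Let $\pm i\beta_j(\sigma)$, with $0<\beta_1\le\dots\le\beta_d$, be its non-zero eigenvalues with respect to the metric. The \emph{frequencies} $\beta_j$ are homogeneous of degree one. Their resonances of order at most four form the set
\[ \mathcal R(\sigma)=\Big\{k\in\Z^d:\ \sum_j|k_j|\le4,\ k\cdot\beta(\sigma)=0\Big\}. \]
We call $\sigma$ \emph{regular} if $d\geq1$ and both $d$ and $\mathcal R$ are constant near $\sigma$.

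The set $\Sreg$ of regular covectors is open and dense in $\Sigma$. Indeed, $d$ and $\mathcal R$ are semicontinuous and take finitely many values. Moreover, if $d$ vanished on an open subset of $\Sigma$, then $\D$ would be integrable on an open subset of $M$.

\subsubsection{Flows on $\Sigma$}

Let $U$ be a connected component of $\Sreg$. The frequencies have constant multiplicities on $U$, so they are smooth. For $s$ in the simplex $\mathbf S=\{s\in\R_+^d:\sum s_j=1\}$, we set
\[ \rho_s=\sum_{j=1}^d s_j\beta_j . \]

If $d'=0$, then $U$ is symplectic. The Hamiltonian vector field $\vec\rho_s$ on $U$ commutes with dilations and descends to $SU$.

If $d'\ge1$, the map $X\mapsto\vec h_X(\sigma)$ identifies $\K_\sigma$ with the kernel of the symplectic form on $T_\sigma\Sigma$. Thus $\K$ is tangent to a foliation of $U$ with Riemannian leaves. The curves in these leaves are the abnormal extremals. On each leaf we consider the equation
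\begin{equation}\label{e:newton}
\dot\sigma=v,\qquad \nabla_{\dot\sigma}v=-\tfrac12\,(1-|v|^2)\,\nabla\log\rho_s ,
\end{equation}
where the connection and the gradient are those of the leaf. This is Newton's equation for the energy $|v|^2+c\rho_s=1$, with $c\geq0$ constant. It is invariant under dilations. Hence it defines a smooth vector field $\mathcal N_s$ on the closed unit ball bundle $B\K\to SU$, tangent to the boundary.

A measure $m$ is called \emph{invariant} under a vector field $V$ if $\int Vf\,dm=0$ for all smooth compactly supported $f$. Equivalently, the local flow of $V$ preserves $m$.

\subsubsection{Invariance properties}

\begin{theorem}\label{t:main}
Let $\nu$ be a QL of $P$ and let $U$ be a connected component of $\Sreg$. There are a finite non-negative measure $Q$ on $\mathbf S$ and a measurable family $(\nu_s)$ of probability measures on $SU$ such that
\[ \nu_\infty|_{SU}=\int_{\mathbf S}\nu_s\,dQ(s) \]
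and, for $Q$-almost every $s$:
\begin{enumerate}[(i)]
\item if $d'=0$, then $\nu_s$ is invariant under $\vec\rho_s$;
\item if $d'\ge1$, then $\nu_s$ is the projection of a probability measure on $B\K$ invariant under $\mathcal N_s$.
\end{enumerate}
\end{theorem}

A weaker form of (i) survives resonances and crossings of frequencies. Let $\Sigma^\circ$ be the open set where $d'=0$. The frequencies are locally Lipschitz there. For $\sigma\in\Sigma^\circ$, let $\mathcal C(\sigma)\subset T_\sigma\Sigma$ be the convex hull of all limits of the vectors $\vec\beta_j(\sigma')/\beta_j(\sigma')$, where $1\le j\le d$ and $\sigma'\to\sigma$ through points at which $\beta_j$ is differentiable.

\begin{theorem}\label{t:drift}
Let $\nu$ be a QL of $P$. There is a measurable homogeneous vector field $\mathcal W$ on $\Sigma^\circ$, with $\mathcal W(\sigma)\in\mathcal C(\sigma)$ for $\nu_\infty$-almost every $\sigma$, such that
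\begin{equation}\label{e:drift}
\int_{S\Sigma^\circ}\mathcal Wa\,d\nu_\infty=0
\end{equation}
for every $a\in C^\infty(\Sigma^\circ)$ which is homogeneous of degree one and has compact support in $S\Sigma^\circ$.

If $\Sigma^\circ=\Sigma$, that is, if $\D$ is fat (for instance contact), then $\pi_*\nu$ has no atoms. Moreover, $\pi_*\nu_\infty(B(q,r))\le Cr^2$ for all sub-Riemannian balls, with $C$ independent of $\nu$.
\end{theorem}

\subsubsection{Arbitrary Quantum Limits}

Let $\Hb$ be a compact quotient of the three-dimensional Heisenberg group, with left-invariant frame $X,Y,\partial_z$ and $[X,Y]=-\partial_z$. Let $\T=\R/\Z$, with coordinate $t$, and let $M=\Hb\times\T$ carry its Haar probability measure. To a smooth function $b>0$ on $M$ and a smooth vector field $W$ on $\Hb$ we associate
\[ P_{b,W}=X^*bX+Y^*bY+T^*T,\qquad T=\partial_t+W . \]
This is the sub-Laplacian of the frame $(\sqrt b\,X,\sqrt b\,Y,T)$. The structure is quasi-contact, and in particular equiregular of step two.

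We call a non-empty compact set $K\subset\Hb$ \emph{accessible} if it is a Hausdorff limit of connected open subsets of $\Hb\setminus K$. Let $\mathscr X_K$ be the closure, among all pairs $(b,W)$ as above and in the $C^\infty$ topology, of the set of pairs equal to $(1,0)$ near $K\times\T$. It is a Baire space. Its elements agree with $(1,0)$ to infinite order on $K\times\T$.

\begin{theorem}\label{t:flex}
Let $K$ be accessible. For a residual set of $(b,W)\in\mathscr X_K$, every probability measure on $K\times\T$ is the projection of a QL of $P_{b,W}$ carried by $S\Sigma$.
\end{theorem}

Accessible sets can have volume arbitrarily close to one. Indeed, $\Hb$ is a circle bundle over a two-torus, and an open fundamental square of that torus contains Jordan curves of nearly full area \cite{Osg}. By the Schoenflies theorem, the preimage of such a curve is accessible.

Thus, for every $\varepsilon>0$, there are sub-Laplacians arbitrarily close to $-X^2-Y^2-\partial_t^2$, and a compact set of volume greater than $1-\varepsilon$, such that every probability measure on this set is a weak limit of measures $|\varphi_k|^2\mu$. This includes the Dirac mass at each of its points.

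\subsubsection{Comments on the main results}

\paragraph{Scope of Theorem \ref{t:main}.}
The theorem describes all of $\nu_\infty$ whenever $\Sreg=\Sigma$. This holds in the following cases.
\begin{itemize}
\item Contact structures of any dimension with constant ratios $\beta_j/\beta_1$, such as contact metric and strictly pseudoconvex CR manifolds. The fields $\vec\rho_s$ are then multiples of one Reeb field, so every $\nu_\infty$ is Reeb invariant.
\item Contact structures in dimension five and quasi-contact structures in dimension six, when $\beta_2/\beta_1$ avoids the values $1,2,3$.
\item Structures whose nilpotent approximations are all of H-type.
\item All structures of rank three and step two.
\end{itemize}
In general $\Sigma\setminus\Sreg$ can carry mass, notably in step at least three. Outside $\Sreg\cup\Sigma^\circ$ we prove only Proposition~\ref{p:balance}.

\paragraph{Relation between the theorems.}
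In Theorem~\ref{t:flex}, a flow on $M$ that preserves all the measures $\pi_*\nu_\infty$ must fix $K\times\T$ pointwise. This is consistent with Theorem~\ref{t:main}(ii), because the points $(\sigma,0)$ above $K\times\T$ are equilibria of \eqref{e:newton}. One might expect a slower Reeb-type drift to take over at equilibria. Theorem~\ref{t:flex} shows that there is no such law in general.

The mechanism is as follows. A wave with eigenvalue $h^{-2}$ travelling around a closed abnormal curve drifts transversally to $\D$ by $O(h)$ per turn. A holonomy of size $h$ cancels this drift. Small variations of $\beta_1$ then prescribe the speed along the curve, and hence the density of the wave. The construction is specific to the smooth category, and we do not know an analytic example.

\subsection{Related problems and bibliographical comments}

\paragraph{Quantum Limits of sub-Laplacians.}
The form of Theorem~\ref{t:main} and the Hamiltonians $\rho_s$ are modelled on \cite{Let}, where exact commutation also gives access to non-regular strata. Other invariance results concern H-type groups \cite{FF}, perturbed contact sub-Laplacians in dimension three \cite{AR,Riv}, and the flat Martinet operator \cite{Arn}. Benedetto \cite{Ben} proved quantum ergodicity on contact metric manifolds, and Savale \cite{Sav} proved it on quasi-contact four-manifolds. These two theorems assume ergodicity and concern a subsequence of density one. Equation \eqref{e:newton} is the analogue, in any dimension and corank, of the flow along which Savale propagates singularities.

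\paragraph{Normal forms.}
The drift and the motion \eqref{e:newton} are familiar from the theory of a charged particle in a strong magnetic field. Lemma~\ref{l:nf} is a finite-order homogeneous version of the Birkhoff normal forms in \cite{CHT,Sav,Mor1,Mor2}. As in \cite{AR}, we adapt the test operators instead of conjugating $P$ by a Fourier integral operator. We test only against polynomials in the actions and then solve a moment problem. This treats all scales between $|p|\sim\sqrt{\lambda_k}$ and $|p|\sim\lambda_k$ at once.

\paragraph{Modes and quasimodes.}
The quasimodes in Section~\ref{s:flex} are inspired by Gaussian beams on stable closed geodesics \cite{Ral}. To obtain true eigenfunctions we compare the speeds of eigenvalues and quasi-eigenvalues in a family. This idea is due to Hassell \cite{Has} and was developed by Gomes and Hassell \cite{GH}. We prove the version we need in Lemma~\ref{l:track}.

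\paragraph{Structure of the paper.}
Proposition~\ref{p:balance} is proved in Section~\ref{s:balance}. Section~\ref{s:prelim} constructs approximately conserved actions. Theorems~\ref{t:main}, \ref{t:drift} and~\ref{t:flex} are proved in Sections~\ref{s:main}, \ref{s:drift} and~\ref{s:flex}. The last section is independent of the others.

\section{Proof of Proposition \ref{p:balance}}\label{s:balance}

\subsection{The measures $\langle B\rangle_n$}

Since $[X_i,\Psi^0]\subset\Psi^0$, the spaces $\A^n$ are stable under adjoints and satisfy $\A^n\A^{n'}\subset\A^{n+n'}$. For $n\geq1$ we also have $[\Psi^0,\A^n]\subset\A^{n-1}$.

The Rothschild--Stein estimates \cite[Theorems 16 and 18]{RS} give $\|Bu\|\le C(\|P^nu\|+\|u\|)$ for $B\in\A^{2n}$. Applying them to $B^*B$, we get
\[ \|B\varphi_k\|=O(\lambda_k^{n/2})\qquad\text{for }B\in\A^n . \]
The sequence $\lambda_k^{-n/2}B\varphi_k$ is thus bounded, and it tends weakly to zero. Along a subsequence it has a joint microlocal defect measure with $\varphi_k$ \cite{Ger}. A diagonal extraction over the countably many words $X_{i_1}\cdots X_{i_l}$ gives \eqref{e:defmom} for all $B$ and $n$.

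\begin{lemma}\label{l:mom}
\begin{enumerate}[(1)]
\item The measure $\langle B\rangle_n$ is absolutely continuous with respect to $\nu_\infty=\langle\Id\rangle_0$. For $C\in\Psi^0$ we have $\langle CB\rangle_n=\sigma_P(C)\langle B\rangle_n$. Moreover $\langle BP\rangle_{n+2}=\langle B\rangle_n$.
\item For any finite family $B_n\in\A^n$, the measure $\sum_{n,n'}\langle B_n^*B_{n'}\rangle_{n+n'}$ is non-negative.
\end{enumerate}
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives $|\int f\,d\varpi_{B,n}|\le C\|f\|_{L^2(\nu)}$. The identities in (1) follow from the definition. For (2), commuting $A$ with $B_n^*$ does not change the limit in \eqref{e:defmom}. So the sum is the restriction to $S\Sigma$ of the defect measure of $\sum_n\lambda_k^{-n/2}B_n\varphi_k$.
\end{proof}

\subsection{End of the proof}

We first check that $\varpi_{B',n}=\sigma_P(B')\nu_0$ on $U^*M$ for $B'\in\A^n$, where $\sigma_P(B')$ is the symbol of order $n$. Note that an operator of order $l\ge0$ microsupported away from $\Sigma$ belongs to $\A^l$.

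Let $F\in\Psi^0$ be microsupported away from $\Sigma$. Let $R\in\Psi^1$ be positive and elliptic, with symbol $\sqrt{g^*}$ near the microsupport of $F$. Then
\[ (R^2-\lambda_k)F\varphi_k=(R^2F-FP)\varphi_k=O(\lambda_k^{1/2}), \]
so $(R-\lambda_k^{1/2})F\varphi_k=O(1)$. If $C\in\Psi^{l-1}$ is microsupported away from $\Sigma$ and $l\ge1$, it follows that
\[ (F^*RC\varphi_k,\varphi_k)=\lambda_k^{1/2}(F^*C\varphi_k,\varphi_k)+O(\lambda_k^{(l-1)/2}). \]
Modulo smoothing operators, every operator of order $l$ microsupported away from $\Sigma$ has the form $F^*RC$. The claim follows by induction on the order.

Now let $B$ be as in Proposition~\ref{p:balance}, with principal symbol $b$. Since $([P,B]\varphi_k,\varphi_k)=0$, we have
\[ \langle i[P,B]\rangle_n(S\Sigma)+\int_{U^*M}\{g^*,b\}\,d\nu_0=0 . \]
It remains to show that the integral vanishes, although $b$ may be unbounded on $U^*M$. The function $\{g^*,b\}$ is bounded there, because $[P,B]\in\A^n$. The geodesic flow $\phi_t$ is complete and preserves $\nu_0$. We may assume that $b$ is real. Its truncation $b_R=\max(-R,\min(b,R))$ satisfies $\int(b_R\circ\phi_1-b_R)\,d\nu_0=0$, and the integrand is bounded by $\sup|\{g^*,b\}|$. Letting $R\to\infty$ gives
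\[ 0=\int(b\circ\phi_1-b)\,d\nu_0=\int\{g^*,b\}\,d\nu_0 , \]
which proves the proposition. \qed

\section{Preliminaries for the proof of Theorem \ref{t:main}}\label{s:prelim}

We work microlocally in a small conic neighborhood of a point $\sigma_0\in\Sigma$ at which the Goh form is non-zero. Operators are cut off to this neighborhood, and identities are asserted on a smaller one. All functions on $T^*M\setminus0$ are smooth and homogeneous, and $\I$ is the ideal of those vanishing on $\Sigma$. We use the quantization $\Op$ and the classes $\Psi^{m,k}$ of Appendix~\ref{a:pdo}.

\subsection{Negligible operators}

\begin{lemma}\label{l:negl}
Near $\sigma_0$ we have $\Psi^{n,n}\subset\A^n$. If $B\in\Psi^{n,n+1}$, then $\langle B\rangle_n=0$.
\end{lemma}

\begin{proof}
Some bracket $Z=[X_i,X_{i'}]\in\A^2$ is elliptic near $\sigma_0$. Suppose that $B\in\Psi^{n,n}$ has order $n-j\ge1$. Its principal symbol lies in $\I^{n-2j}$. If $2j\le n$, it is the principal symbol of a sum of operators $CZ^jX_{i_1}\cdots X_{i_{n-2j}}$ with $C\in\Psi^0$. If $2j>n$, it is the principal symbol of an operator $CZ^{n-j}$. These operators lie in $\A^n\cap\Psi^{n,n}$. We subtract them and iterate until the order is zero.

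Now let $B\in\Psi^{n,n+1}$, and let $\Lambda\in\Psi^1$ be elliptic and invertible. By the first part, $\Lambda B\in\A^{n+1}$. So $B$ is a sum of terms $C'B'$, where $B'\in\A^n$ and $C'$ has the form $\Lambda^{-1}CX_i$ or $\Lambda^{-1}C$. Each $C'$ lies in $\Psi^0$, and its symbol of order zero vanishes on $\Sigma$. We conclude by Lemma~\ref{l:mom}(1).
\end{proof}

For $B,B'\in\Psi^{n,n}$, we write $B\equiv B'$ when $B-B'\in\Psi^{n,n+1}$.

\subsection{A normal form of order four}

Assume that $\sigma_0$ lies in a component $U$ of $\Sreg$. An \emph{adapted system} consists of complex functions $z_1,\dots,z_d$ of degree $1/2$ and real functions $\eta_1,\dots,\eta_{d'}$ of degree $1$, such that $z,\bar z,\eta$ generate $\I$ and their only non-zero Poisson brackets are $\{z_j,\bar z_j\}=2i$.

Adapted systems exist by the homogeneous Darboux theorem \cite[Theorem 21.2.4]{Ho3}. It applies because the symplectic form has constant rank on $U$ and the Liouville form does not vanish on $T_{\sigma_0}\Sigma$. It provides homogeneous symplectic coordinates $(x,\xi)$ in which
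\[ \Sigma=\{x_j=\xi_j=0\ (j\le d),\quad \xi_{d+r}=0\ (r\le d')\}, \]
and in which a further momentum $\xi_*$ is positive. We take $z_j=\xi_*^{1/2}x_j+i\xi_*^{-1/2}\xi_j$ and $\eta_r=\xi_{d+r}$.

A function is \emph{slow} if it Poisson commutes with all $z_j$ and $\bar z_j$. Every function on $\Sigma$ has a slow extension: extend it to $\{z=0\}$, and then make it constant along the commuting Hamiltonian flows of $\operatorname{Re}z_j$ and $\operatorname{Im}z_j$. We use the same letter for a function on $\Sigma$ and for a slow extension.

\begin{lemma}\label{l:nf}
There is an adapted system near $\sigma_0$ in which
\begin{equation}\label{e:nf}
g^*=\sum_j\beta_j|z_j|^2+\sum_{r,r'}G_{rr'}\eta_r\eta_{r'}+\sum c_{\alpha\gamma\delta}\,z^\alpha\bar z^\gamma\eta^\delta\quad \bmod \I^5 .
\end{equation}
All coefficients are slow. The last sum runs over $|\alpha|+|\gamma|+|\delta|\in\{3,4\}$ with $\alpha-\gamma\in\mathcal R$. On $\Sigma$, the commuting fields $\vec\eta_r$ form a frame of $\K$, and $(G_{rr'})$ is the dual metric in this frame.
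\end{lemma}

\begin{proof}
The map $X\mapsto h_X$ identifies $\D_q$ with the fiber of $\I/\I^2$ at $\sigma=(q,p)$. The Poisson bracket becomes the Goh form, and the $\eta_r$ span $\K$. Since multiplicities are constant, the Goh form is block diagonal in some smooth orthonormal frame. Hence $g^*$ has the required quadratic part in terms of $\eta$ and of functions
\[ z'=S(\sigma)z+C(\sigma)\eta, \]
where $S(\sigma)$ is a real symplectic map. After a constant linear change of $z$, we may assume $S(\sigma_0)=\Id$.

If $f\in\I^2$ is real of degree one, its time-one flow is a homogeneous symplectic map which fixes $\Sigma$ pointwise. It acts on $\I/\I^2$ by $\exp\{f,\cdot\}$, and it transforms adapted systems into adapted systems. A function $f$ quadratic in $(z,\bar z)$ realizes $S$. A second one, bilinear in $(z,\bar z)$ and $\eta$, realizes $C$. This settles the quadratic terms.

Suppose that the form is reached modulo $\I^n$, with $n=3$ or $4$. Expand the next term in monomials $f=cz^\alpha\bar z^\gamma\eta^\delta$ of total degree $n$ with slow coefficients. Each satisfies
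\[ \{g^*,f\}=-2i\,(\alpha-\gamma)\cdot\beta\;f\quad\bmod\I^{n+1}. \]
The factor does not vanish when $\alpha-\gamma\notin\mathcal R$. The time-one flow of a real $f\in\I^n$ of degree one changes $g^*$ by $\{f,g^*\}$ modulo $\I^{n+1}$. It can therefore be chosen to remove all non-resonant monomials of degree $n$.
\end{proof}

\subsection{Approximately conserved actions}

Let $L=\mathcal R^\perp\subset\R^d$. Then $\beta(\sigma)\in L$ for all $\sigma\in U$. We set
\[ \Omega_j=\Op(|z_j|^2)\in\Psi^{1,2},\qquad Y_r=\Op(\eta_r)\in\Psi^{1,1}. \]

\begin{lemma}\label{l:action}
For $\ell\in L$ we have $[P,\ell\cdot\Omega]\in\Psi^{2,5}$. The class of $\ell\cdot\Omega$ modulo $\Psi^{1,3}$ does not depend on the choice of normal form.
\end{lemma}

\begin{proof}
Write the remainder in \eqref{e:nf} as a sum of products of a function and five generators of $\I$. Quantize every term of \eqref{e:nf} by applying $\Op$ to each factor and averaging over all orderings. The resulting operators have zero subprincipal symbol, so their sum is $P-R_0$ with $R_0\in\Psi^0$.

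The commutator $[R_0,\ell\cdot\Omega]$ lies in $\Psi^{0,1}\subset\Psi^{2,5}$. The quantized remainder lies in $\Psi^{2,5}$, and so does its commutator with $\ell\cdot\Omega$, by \eqref{e:rules}.

It remains to treat a monomial $cz^\alpha\bar z^\gamma\eta^\delta$ of total degree $n\ge2$ with $\alpha-\gamma\in\mathcal R$. If $f$ is one of its factors and has homogeneity $m$, then \eqref{e:weyl} gives
\[ [\ell\cdot\Omega,\Op(f)]=\kappa_f\Op(f)\quad\bmod\Psi^{m-2}. \]
Here $\kappa_{z_j}=-2\ell_j$, $\kappa_{\bar z_j}=2\ell_j$ and $\kappa_c=\kappa_{\eta_r}=0$. The constants $\kappa_f$ add up to $-2\ell\cdot(\alpha-\gamma)=0$. Since $\Psi^{m-2}\subset\Psi^{m,4}$, the Leibniz rule puts the commutator in $\Psi^{2,n+3}\subset\Psi^{2,5}$.

For the last assertion, note that $\ell_j=\ell_{j'}$ whenever $\beta_j=\beta_{j'}$. Modulo $\I^3$, the sum of $\beta_j|z_j|^2$ over a group of equal frequencies is the part of $g^*$ belonging to the corresponding invariant subspace of the Goh form. So $\sum\ell_j|z_j|^2$ is intrinsic modulo $\I^3$. The subprincipal symbol of $\ell\cdot\Omega$ is always zero, and the assertion follows.
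\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Lifting the Quantum Limit}

Consider the triples $(\sigma,\xi,I)$ with $\sigma\in U$, $\xi\in\K_\sigma^*$ and $I\in L$. Let $\mathcal Z$ be their quotient by $(\sigma,\xi,I)\sim(t\sigma,\xi,I/t)$ for $t>0$. It is a vector bundle over $SU$. With $\pi_L$ the orthogonal projection onto $L$, we set
\[ \mathcal H=|\xi|^2+I\cdot\beta(\sigma),\qquad \mathcal E=\{\mathcal H=1,\ I\in\pi_L(\R_+^d)\}\subset\mathcal Z . \]
The projection $\mathcal E\to SU$ is proper.

In an adapted system, put $\xi_r=\xi(\vec\eta_r)$. A \emph{monomial} and its quantization are
\begin{equation}\label{e:monomial}
\Phi=a(\sigma)\,\xi^\delta\prod_{k=1}^g(\ell^k\cdot I),\qquad
\widehat\Phi=\Op(a)\,Y^\delta\prod_{k=1}^g(\ell^k\cdot\Omega),
\end{equation}
where $\ell^k\in L$ and $a$ has degree $g$. Then $\Phi$ is a function on $\mathcal Z$, and $\widehat\Phi\in\Psi^{n,n}$ with $n=|\delta|+2g$. By \eqref{e:weyl}, the factors $\Op(a)$, $Y_r$ and $\Omega_j$ can be reordered modulo $\Psi^{n,n+1}$. Likewise, quantizations of slow functions can be merged.

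\begin{lemma}\label{l:lift}
There is a non-negative measure $\Theta$ on $\mathcal E$ such that, for every monomial $\Phi$, the projection of $\Phi\,\Theta$ to $SU$ is $\langle\widehat\Phi\rangle_n$. In particular $\Theta$ projects to $\nu_\infty|_{SU}$.
\end{lemma}

\begin{proof}
We first work locally. Put $E_j=\Op(\beta_j)\Omega_j$. Let $A_j,B_j\in\Psi^{1,1}$ quantize the real and imaginary parts of $\beta_j^{1/2}z_j$. Comparing principal and subprincipal symbols gives
\begin{equation}\label{e:relations}
E_j\equiv A_j^2+B_j^2,\qquad P\equiv\sum_jE_j+\sum_{r,r'}\Op(G_{rr'})Y_rY_{r'} .
\end{equation}
Apart from the pairs $(A_j,B_j)$, any two of the symmetric operators $A_j,B_j,Y_r$ have their commutator in $\Psi^{1,1}\subset\Psi^{2,3}$.

For $\nu_\infty$-almost every $\sigma$, define a linear form $\mathscr L_\sigma$ on polynomials in $(\xi,e)\in\R^{d'}\times\R^d$ by
\[ \langle Y^\delta E^\gamma\rangle_{|\delta|+2|\gamma|}=\mathscr L_\sigma(\xi^\delta e^\gamma)\,\nu_\infty . \]
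Let $p$ be a real polynomial and $\mathcal J\subset\{1,\dots,d\}$. Degree by degree, $p(Y,E)^2\prod_{j\in\mathcal J}E_j$ is equivalent to a sum of operators $B^*B$. Each $B$ is the product of $p(Y,E)$ with one of $A_j,B_j$ for every $j\in\mathcal J$. Lemmas~\ref{l:mom} and~\ref{l:negl}, together with \eqref{e:relations}, give
\[ \mathscr L_\sigma\Big(p^2\prod_{j\in\mathcal J}e_j\Big)\ge0,\qquad
\mathscr L_\sigma\Big(p\cdot\big(|\xi|^2+\textstyle\sum_je_j-1\big)\Big)=0 . \]
Outside a single null set, these hold for all $p$ with rational coefficients, and hence for all $p$.

We use Schm\"udgen's theorem \cite{Sch}: if $\{f_1\ge0,\dots,f_m\ge0\}$ is a compact set defined by polynomials, then a linear form which is non-negative on all $p^2\prod_{j\in\mathcal J}f_j$ is given by a non-negative measure on that set. Thus $\mathscr L_\sigma$ is a probability measure on $\{e\in\R_+^d,\ |\xi|^2+\sum e_j=1\}$. It depends measurably on $\sigma$, since its moments do.

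Integrate these measures against $\nu_\infty$, and push forward by $I=\pi_L((e_j/\beta_j(\sigma))_j)$. Since $\ell\cdot I=\sum\ell_je_j/\beta_j$ for $\ell\in L$, the resulting measure is carried by $\mathcal E$ and has the required moments.

A change of normal form or of slow extension modifies $\Op(a)$ by an element of $\Psi^{g,1}$. It modifies the $Y_r$ by the corresponding change of frame of $\K$, modulo $\Psi^{1,2}$. By Lemma~\ref{l:action}, it modifies $\ell\cdot\Omega$ by an element of $\Psi^{1,3}$. So the moments do not depend on these choices. The fibers of $\mathcal E$ are compact, so the local measures agree on overlaps and define $\Theta$.
\end{proof}

\subsection{Invariance of the lifted measure}

In this subsection $a$ has small support in $SU$. Its slow extension is cut off away from $\Sigma$, so that the operators below are globally defined.

\paragraph{The case $d'=0$.}
Let $\Phi$ and $\widehat\Phi$ be as in \eqref{e:monomial}, but with $a$ of degree $g+1$. Since $a$ is slow near $\Sigma$, \eqref{e:nf} and \eqref{e:weyl} give
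\[ i[P,\Op(a)]=\sum_j\Op(\{\beta_j,a\})\,\Omega_j\quad\bmod\Psi^{g+2,3}. \]
By Lemma~\ref{l:action}, the terms of $[P,\widehat\Phi]$ in which $P$ is commuted with a factor $\ell^k\cdot\Omega$ lie in $\Psi^{2g+2,2g+3}$. Hence, in $\Psi^{2g+2,2g+2}$,
\[ i[P,\widehat\Phi]\equiv\sum_j\Op(\{\beta_j,a\})\,\Omega_j\prod_{k=1}^g(\ell^k\cdot\Omega). \]
On $\Sigma$, the brackets $\{\beta_j,a\}$ are those of the symplectic manifold $U$, and they form a vector of $L$. So the right side is equivalent to a sum of quantized monomials. Proposition~\ref{p:balance} and Lemma~\ref{l:lift} yield
\begin{equation}\label{e:tr1}
\int\{I\cdot\beta,\Phi\}\,d\Theta=0 ,
\end{equation}
where the bracket is taken on $U$ at fixed $I$.

Fix a Riemannian norm $|p|$ on $T^*M$. The functions $\Phi/|p|$ span the fiberwise polynomial functions on $\mathcal Z$ with compact support in the base. By $C^1$ approximation, \eqref{e:tr1} holds whenever $\Phi/|p|\in C_c^\infty(\mathcal Z)$. Take $\Phi=f/|I|$ with $f\in C_c^\infty(\mathcal Z\setminus\{I=0\})$, and note that $I\neq0$ on $\mathcal E$. We find that $\Theta$ is invariant under
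\[ \mathcal V=|I|^{-1}\sum_jI_j\vec\beta_j . \]

\paragraph{The case $d'\ge1$.}
Let $\Phi$ be a monomial. Now \eqref{e:nf} and \eqref{e:weyl} give
\begin{align*}
i[P,\Op(a)]&=2\sum_{r,r'}\Op(G_{rr'}\,\vec\eta_ra)\,Y_{r'}&&\bmod\Psi^{g+1,2},\\
i[P,Y_r]&=-\sum_j\Op(\vec\eta_r\beta_j)\,\Omega_j-\sum_{r',r''}\Op(\vec\eta_rG_{r'r''})\,Y_{r'}Y_{r''}&&\bmod\Psi^{2,3}.
\end{align*}
The commutators with $\ell^k\cdot\Omega$ are again negligible by Lemma~\ref{l:action}. By the Leibniz rule, $i[P,\widehat\Phi]\equiv\widehat{\mathcal V\Phi}$ in $\Psi^{n+1,n+1}$, where
\[ \mathcal V=\sum_r\Big(\frac{\partial\mathcal H}{\partial\xi_r}\,\vec\eta_r-(\vec\eta_r\mathcal H)\,\frac{\partial}{\partial\xi_r}\Big). \]
This is the Hamiltonian vector field of $\mathcal H$ on the cotangent bundles of the leaves, at fixed $I$. Proposition~\ref{p:balance} and Lemma~\ref{l:lift} give $\int\mathcal V\Phi\,d\Theta=0$. By $C^1$ approximation, $\Theta$ is invariant under $\mathcal V$.

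\subsection{Disintegration}

In both cases the local flow of $\mathcal V$ preserves $\Theta$, the set $\mathcal E$, and the ray $\R_+I$. Choose a Borel map $s:\mathcal E\to\mathbf S$ which depends only on this ray and satisfies $I\in\R_+\pi_L(s)$. Its value for $I=0$ is arbitrary. Let $Q=s_*\Theta$, and disintegrate $\Theta=\int\Theta_s\,dQ(s)$.

For every bounded Borel function $\theta$ on $\mathbf S$, the measure $\theta(s)\Theta$ is invariant under $\mathcal V$. Testing against a countable $C^1$-dense family of functions, we see that $\Theta_s$ is invariant for $Q$-almost every $s$. Let $\nu_s$ be its projection to $SU$.

At $\Theta_s$-almost every point, the function $I\cdot\beta$ on $U$ equals $c\rho_s$ for some $c\ge0$. If $d'=0$, then $\mathcal V$ projects to $\vec\rho_s/|\pi_L(s)|$, which proves (i). If $d'\ge1$, identify $\xi$ with a vector $v\in\K_\sigma$ by the metric. Since $c\rho_s(\sigma)=1-|v|^2$ on $\mathcal E$, the field $\mathcal V$ projects to $2\mathcal N_s$ on $B\K$. This proves (ii). \qed

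\section{Proof of Theorem \ref{t:drift}}\label{s:drift}

\subsection{The drift law}

For $\sigma\in\Sigma^\circ$, the fiber of $\I^2/\I^3$ is the space of quadratic forms on the symplectic orthogonal $N_\sigma$ of $T_\sigma\Sigma$. The Poisson bracket induces the usual bracket of quadratic forms. The class $\mathsf Q_\sigma$ of $g^*$ equals $\sum\beta_j(\sigma)|z_j|^2$ in suitable complex symplectic coordinates on $N_\sigma$.

By Lemmas~\ref{l:mom} and~\ref{l:negl}, for $\nu_\infty$-almost every $\sigma$ there is a linear form $m_\sigma$ on this fiber such that
\[ \langle\Op(F)\rangle_2=m_\sigma(F)\,\nu_\infty\qquad\text{for }F\in\I^2\text{ of degree }2 . \]
It is non-negative on squares, and $m_\sigma(\mathsf Q_\sigma)=1$.

Let $a$ be real, of degree one and of small conic support, with $\vec a$ tangent to $\Sigma$. Then $\{g^*,a\}\in\I^2$, and Proposition~\ref{p:balance} applied to $\Op(a)$ gives
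\begin{equation}\label{e:stat}
\int m_\sigma(\{g^*,a\})\,d\nu_\infty=0 .
\end{equation}
Apply this first to $a=fF$, with $F\in\I^2$ and $f$ arbitrary. We find that, for almost every $\sigma$,
\begin{equation}\label{e:fast}
m_\sigma(\{\mathsf Q_\sigma,F\})=0\quad\text{for every quadratic form $F$ on }N_\sigma .
\end{equation}

Since $\Sigma^\circ$ is symplectic, every function on it has an extension $a$ with $\vec a$ tangent to $\Sigma$. Suppose that $d(a|_\Sigma)$ vanishes at $\sigma$. Then the flow of $\vec a$ fixes $\sigma$ and acts on $N_\sigma$ by linear symplectic maps, so $m_\sigma(\{g^*,a\})=0$ by \eqref{e:fast}. Hence the formula
\[ da(\mathcal W(\sigma))=m_\sigma(\{g^*,a\}) \]
defines a vector $\mathcal W(\sigma)\in T_\sigma\Sigma$, and \eqref{e:stat} becomes \eqref{e:drift}.

We now show that $\mathcal W(\sigma)\in\mathcal C(\sigma)$. Let $\mathsf Q^t$ be the class at $\sigma$ of $g^*\circ\exp(-t\vec a)$. Its frequencies are $\beta_j(\exp(-t\vec a)\sigma)$, and its derivative $\dot{\mathsf Q}$ at $t=0$ is the class of $\{g^*,a\}$. The monomials $z_jz_k$ and $\bar z_j\bar z_k$ are brackets with $\mathsf Q_\sigma$, and so is $z_j\bar z_k$ if $\beta_j\ne\beta_k$. After a unitary change of coordinates within each group of equal frequencies, we can therefore write
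\[ \dot{\mathsf Q}=\sum_jb_j|z_j|^2+\{\mathsf Q_\sigma,F\}. \]
Then $\mathsf Q^t$ is symplectically conjugate to $\sum(\beta_j+tb_j)|z_j|^2+O(t^2)$. Up to order within each group, the $b_j$ are thus the right derivatives of the frequencies along $-\vec a$.

The numbers $e_j=\beta_jm_\sigma(|z_j|^2)$ are non-negative with sum one. Hence
\[ da(\mathcal W(\sigma))=\sum_je_j\frac{b_j}{\beta_j}\le\max_j\frac{b_j}{\beta_j}\le\max_{\mathcal C(\sigma)}da . \]
The last inequality uses $d\beta_j(-\vec a)=da(\vec\beta_j)$, and the fact that a directional derivative of a Lipschitz function is at most the upper limit of the same derivative at nearby points of differentiability \cite[Theorem 2.5.1]{Cla}. The covector $da(\sigma)\in T_\sigma^*\Sigma$ is arbitrary and $\mathcal C(\sigma)$ is compact and convex. So $\mathcal W(\sigma)\in\mathcal C(\sigma)$.

\subsection{Non-concentration}

Assume that $\Sigma^\circ=\Sigma$. The field $|p|\mathcal W$ is bounded independently of $\nu$, and Euler's identity gives $p(d\pi\,\mathcal W)=1$.

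Fix $\sigma_0\in\Sigma$, a local section $\alpha$ of $\Sigma$ through $\sigma_0$, and coordinates on $M$ near $\pi(\sigma_0)$. For $q$ near $\pi(\sigma_0)$, let $\zeta_q(q')=\alpha(q)\cdot(q'-q)$. Since $\alpha(q)$ annihilates $\D_q$, we have $|\zeta_q|\le Cr^2$ on $B(q,r)$. Moreover $|p|\mathcal W\zeta_q\ge c>0$ on a conic neighborhood of $\sigma_0$, uniformly in $q$.

Let $\chi\ge0$ be of degree zero and supported in this neighborhood. Applying \eqref{e:drift} to $a=|p|\chi\arctan(\zeta_q/r^2)$ gives
\[ \frac c{r^2}\int\frac{\chi\,d\nu_\infty}{1+\zeta_q^2/r^4}\le\frac\pi2\int\big|\mathcal W(|p|\chi)\big|\,d\nu_\infty\le C . \]
A finite covering of $S\Sigma$ yields $\pi_*\nu_\infty(B(q,r))\le Cr^2$. Finally, $\pi_*\nu_0$ has no atoms, because $\nu_0$ is finite and invariant under a flow whose trajectories move in $M$ at unit speed. \qed

\section{Proof of Theorem \ref{t:flex}}\label{s:flex}

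In this section $M=\Hb\times\T$ and $|\nabla_Hu|^2=|Xu|^2+|Yu|^2$. The fields $X,Y$ control half a derivative along $\Hb$. Writing $\partial_t=T-W$, we then control $\partial_tu$ in $H^{-1/2}(M)$. Therefore
\begin{equation}\label{e:subell}
\|u\|_{H^{1/2}(M)}^2\le C\big((P_{b,W}u,u)+\|u\|^2\big),
\end{equation}
locally uniformly in $(b,W)$. In particular $P_{b,W}$ has $O(\Lambda^4)$ eigenvalues below $\Lambda\geq1$.

\subsection{Preliminary steps}

\subsubsection{From approximate eigenvalues to eigenfunctions}

\begin{lemma}\label{l:track}
Let $\mathsf q_a=\mathsf q+\sum_{i=1}^ma_i\mathsf r_i$, for $a\in[0,1]^m$, be closed non-negative quadratic forms with discrete spectrum, depending on a small parameter $h$. Assume that:
\begin{enumerate}[(1)]
\item $\sum_i|\mathsf r_i|\le\mathsf q/2$, and $\mathsf q$ has $O(h^{-8})$ eigenvalues below $4h^{-2}$;
\item there is a smooth real function $E(a)\le\frac32h^{-2}$, with second derivatives bounded uniformly in $h$, such that $\operatorname{dist}(E(a),\operatorname{spec}\mathsf q_a)\le h^{30}$ for all $a$.
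\end{enumerate}
Then, for small $h$, there are $a\in[0,1]^m$ and an eigenvalue $\lambda$ of $\mathsf q_a$ with $|\lambda-E(a)|\le h^{30}$, all of whose normalized eigenfunctions satisfy
\[ |\mathsf r_i(\varphi)-\partial_iE(a)|\le h^2\qquad(1\le i\le m). \]
\end{lemma}

\begin{proof}
Let $\lambda_j(a)$ be the ordered eigenvalues, and let $J$ be the number of eigenvalues of $\mathsf q$ below $4h^{-2}$. We have $\mathsf q/2\le\mathsf q_a\le3\mathsf q/2$. By the min-max principle, only the $\lambda_j$ with $j\le J$ can come within $h^{30}$ of $E$, and these are Lipschitz with constant $O(h^{-2})$. Each sum $\lambda_1+\dots+\lambda_j$ is an infimum of affine functions of $a$, so it is concave.

Fix $j\le J$, and let $F$ be the restriction of $\lambda_j-E$ to a segment parallel to the $i$-th axis. Since $\lambda_j$ is a difference of two concave functions with Lipschitz constants $O(h^{-10})$, the total variation of $F'$ is $O(h^{-10})$. Cut the segment into $O(h^{-12})$ intervals, inside each of which $F'$ oscillates by at most $h^2/2$.

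If $|F'|>h^2$ somewhere inside such an interval, then $F$ is monotone there with $|F'|\ge h^2/2$. The set $\{|F|\le h^{30}\}$ then meets the interval in a set of length at most $4h^{28}$. Hence $\{|F|\le h^{30},\ |F'|>h^2\}$ has length $O(h^{16})$.

Apply Fubini's theorem and sum over $i$ and $j$. For $a$ outside a set of measure $O(h^8)$, all the derivatives $\partial_i\lambda_j(a)$ with $j\le J$ exist, and
\[ |\lambda_j(a)-E(a)|\le h^{30}\ \Longrightarrow\ |\partial_i\lambda_j(a)-\partial_iE(a)|\le h^2\quad\text{for all }i. \]
Choose such an $a$ in the open cube, and an eigenvalue $\lambda$ given by (2). By first-order perturbation theory \cite[Chapter VII]{Kato}, the numbers $\partial_i\lambda_j(a)$ with $\lambda_j(a)=\lambda$ are the eigenvalues of the restriction of $\mathsf r_i$ to the eigenspace. The conclusion follows.
\end{proof}

\subsubsection{Reduction to a density statement}

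Let $\mathcal O$ be a weakly open set of probability measures on $M$, and let $\Lambda>0$. Let $\mathscr X(\mathcal O,\Lambda)$ be the set of $(b,W)\in\mathscr X_K$ such that $P_{b,W}$ has an eigenvalue $\lambda>\Lambda$ all of whose normalized eigenfunctions satisfy $|\varphi|^2\mu\in\mathcal O$.

This set is open. To see this, let $(b_k,W_k)$ converge to one of its points $(b,W)$, with eigenvalue $\lambda$. An eigenfunction for $\lambda$ is smooth, so it is a quasimode of $P_{b_k,W_k}$ with error tending to zero. These operators therefore have eigenvalues $\lambda_k\to\lambda$. By \eqref{e:subell}, any associated normalized eigenfunctions converge in $L^2$, along a subsequence, to an eigenfunction for $\lambda$. Their densities thus lie in $\mathcal O$ for large $k$.

\begin{proposition}\label{p:dense}
If $\mathcal O$ contains a measure carried by $K\times\T$, then $\mathscr X(\mathcal O,\Lambda)$ is dense in $\mathscr X_K$.
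\end{proposition}

This implies Theorem~\ref{t:flex}. Let $\mathcal O$ run over the members of a countable base which satisfy the hypothesis, and let $\Lambda$ run over the positive integers. By Baire's theorem, for a residual set of pairs, every probability measure on $K\times\T$ is a limit of densities $|\varphi_k|^2\mu$ with $\lambda_k\to\infty$. It is then the projection of a QL $\nu$. If the measure has finite support, the geodesic invariance of $\nu_0$ forces $\nu_0=0$. Finitely supported measures are dense, and the set of QLs carried by $S\Sigma$ is compact. So every probability measure on $K\times\T$ is the projection of such a QL.

\subsection{Proof of Proposition \ref{p:dense}}

Fix a pair $(b_0,W_0)$ equal to $(1,0)$ near $K\times\T$, and an open neighborhood $\mathscr N$ of it in $\mathscr X_K$. We construct a point of $\mathscr N\cap\mathscr X(\mathcal O,\Lambda)$.

\subsubsection{Step 1: a long closed abnormal curve}

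Since $K$ is accessible, there is a connected open set $G\subset\Hb\setminus K$ such that $(b_0,W_0)=(1,0)$ on $G\times\T$, and such that $\mathcal O$ contains a measure with finite support in $G\times\T$. Every knot in a contact three-manifold is a $C^0$ limit of Legendrian knots \cite[Theorem 3.3.1]{Gei}. Hence there is an embedded closed horizontal curve $\Gamma\subset G$ such that $\mathcal O$ contains a finitely supported measure on $\Gamma\times\T$.

Parametrize $\Gamma$ by arclength $\vartheta$, and let $|\Gamma|$ be its length. Complete $\dot\Gamma$ to a horizontal orthonormal frame $(\dot\Gamma,\Gamma^\perp)$ with the orientation of $(X,Y)$. Let $\alpha$ be the contact form of $\Hb$ with $\alpha(\partial_z)=1$. Near $\Gamma$ we use the coordinates
\[ (\vartheta,u,\zeta)\longmapsto\Gamma(\vartheta)\cdot\exp\big(u\,\Gamma^\perp(\vartheta)+\zeta\partial_z\big). \]
In them $\alpha=d\zeta-\iota(\vartheta,u)\,d\vartheta$, with $\iota=u+O(u^2)$. Let $W_\Gamma$ be the field $\partial_\vartheta$ of the coordinates $(\vartheta,\iota,\zeta)$. Its flow preserves $\alpha$, has period $|\Gamma|$, and carries the frame $(\dot\Gamma,\Gamma^\perp,\partial_z)$ along $\Gamma$ to itself.

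Let $\chi_0\in C_c^\infty(G)$ equal $1$ near $\Gamma$ and be supported where $W_\Gamma$ is defined. For an integer $n$, consider
\[ W_1=W_0+n^{-1}|\Gamma|\,\chi_0W_\Gamma,\qquad \gamma(t)=\big(\Gamma(|\Gamma|t/n),\,t\bmod1\big),\quad t\in\R/n\Z . \]
The curve $\gamma$ is an embedded closed orbit of $\partial_t+W_1$, and it becomes dense in $\Gamma\times\T$ as $n\to\infty$. Fix $n$ so large that $(b_0,W_1)\in\mathscr N$ and that $\mathcal O$ contains a probability measure
\[ \mathfrak m=\frac{dt}{\tau_1(t)}\quad\text{on }\gamma,\qquad \tau_1\in C^\infty(\R/n\Z),\quad\tau_1>0 . \]
Choose real functions $f_1=1,f_2,\dots,f_m\in C^\infty(M)$ and $\delta>0$ such that $\mathcal O$ contains every probability measure whose integrals against the $f_i$ are within $\delta$ of $\int f_i\,d\mathfrak m$.

Near $\gamma$ we use coordinates $(t,w,z)$ with $t\in\R/n\Z$ and $w=(x,y)$. Here $(x,y,z)$ are exponential coordinates on $\Hb$, centered at $\Gamma(|\Gamma|t/n)$ and relative to the frame $(\dot\Gamma,\Gamma^\perp,\partial_z)$. The density $\mu$ is a constant multiple of $dt\,dw\,dz$. A $t$-dependent rotation of $(X,Y)$ does not change $P_{b,W}$, so we may assume
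\[ X=\partial_x+\tfrac y2\partial_z,\qquad Y=\partial_y-\tfrac x2\partial_z . \]
The field $\partial_t+W_1$ becomes $\partial_t+V_t$, where $V_t$ preserves $\alpha$. Hence
\[ V_t=-\partial_yH_t\,\partial_x+\partial_xH_t\,\partial_y+\big(H_t-\tfrac12w\cdot\partial_wH_t\big)\partial_z \]
for a smooth function $H_t(w)$. In particular $V_t$ is divergence free. Its flow fixes the origin with differential equal to the identity, so $H_t=O(|w|^3)$. The flow from time $0$ to time $n$ is the identity. Considering its Taylor coefficients of order two in $w$, we see that the cubic part of $H_t$ satisfies
\begin{equation}\label{e:cubic}
\int_0^nH_t^{(3)}\,dt=0 .
\end{equation}

\subsubsection{Step 2: the perturbation and its quasimodes}

Let $\chi\in C_c^\infty(G\times\T;[0,1])$ equal $1$ near $\gamma$ and be supported in the domain of the coordinates. For small $\kappa>0$, set $\tau=\kappa\tau_1<1$ and
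\begin{equation}\label{e:theta}
\theta=-\frac1n\int_0^n\frac{1-\tau^2}{2\tau}\,dt .
\end{equation}
For $h>0$ and $a\in[0,1]^m$, define
\begin{equation}\label{e:pert}
b=b_0+\chi\Big(-\tau(t)^2+\kappa|w|^2+\kappa z^2+h^3\sum_ia_if_i\Big),\qquad W=W_1+h\theta\chi_0\partial_z .
\end{equation}
If $\kappa$ is small, and then $h$ is small, these pairs lie in $\mathscr N$. We fix $\kappa$ for now. We restrict $h$ to the sequence, tending to zero, on which $\int_0^n(\tau-\theta)\,dt\in2\pi h\Z$.

\begin{lemma}\label{l:quasi}
There is a real function
\[ E(a)=h^{-2}+e_0+h\Big(e_1+\sum_ia_i\int f_i\,d\mathfrak m\Big)+h^2R(h,a), \]
with constants $e_0,e_1$ and a polynomial $R$, such that $\operatorname{dist}(E(a),\operatorname{spec}P_{b,W})=O(h^{31})$ uniformly in $a$.
\end{lemma}

\begin{proof}
We look for a quasimode
\[ u=e^{iz/h^2+iS(t)/h}\,v(t,w/h,z/h),\qquad S'=\tau-\theta , \]
with $E=h^{-2}+e_0+he$. The exponential is $n$-periodic in $t$ by the choice of $h$. The amplitude $v$ is a formal series in $h$. Its coefficients lie in the space $\mathscr S$ of functions of $(t,w,r)$ which are smooth and $n$-periodic in $t$, with values in the Schwartz class in $(w,r)$. From now on $w$ denotes the rescaled variable. We put $D=-i\partial_r$ and $D_t=-i\partial_t$.

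\emph{Formal expansion.} Taylor expand the coefficients at $\gamma$. Acting on $v$, the operator $-ihT$ becomes
\[ \tau+h(D_t+\theta D)+h^2\widehat V_t+O(h^3),\qquad
\widehat V_t=i\,\partial_yH^{(3)}_t\partial_x-i\,\partial_xH^{(3)}_t\partial_y-\tfrac12H^{(3)}_t . \]
The fields $hX$ and $hY$ become $\partial_x+\frac i2y(1+hD)$ and $\partial_y-\frac i2x(1+hD)$.

Conjugate by the formal dilation $\exp(\frac12\log(1+hD)\,w\cdot\partial_w)$. It equals $\Id+O(h)$ and commutes with $t$, $D_t$ and $D$. It turns the last two operators into $(1+hD)^{1/2}\widehat X$ and $(1+hD)^{1/2}\widehat Y$, where $\widehat X=\partial_x+\frac i2y$ and $\widehat Y=\partial_y-\frac i2x$. With $\mathcal L=-\widehat X^2-\widehat Y^2$, the operator $h^2(P_{b,W}-E)$ becomes
\[ A=(1-\tau^2)(\mathcal L-1)+hA_1+h^2A_2+O(h^3), \]
where
\begin{align*}
A_1&=\tau D_t+D_t\tau+\big(2\theta\tau+(1-\tau^2)\mathcal L\big)D,\\
A_2&=(D_t+\theta D)^2+2\tau\widehat V_t+\kappa\big(r^2\mathcal L+\widehat X^*|w|^2\widehat X+\widehat Y^*|w|^2\widehat Y\big)-e_0 .
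\end{align*}
The coefficients of $A$ act on $\mathscr S$ and are polynomial in $(a,e)$. These parameters first appear at order $h^3$, through the term $\sum_ia_if_i(\gamma(t))\mathcal L-e$.

We use the following reduction three times. Suppose that a formal series acts on a direct sum of two spaces, and that its leading term is zero on the first and an automorphism of the second. In block notation, $Av=0$ is then equivalent to
\[ \big(A^{11}-A^{12}(A^{22})^{-1}A^{21}\big)v^1=0,\qquad v^2=-(A^{22})^{-1}A^{21}v^1 . \]
We divide the first equation by $h$. The off-diagonal blocks are $O(h)$, so the first term containing $(a,e)$ is simply replaced by its compression to the first space.

\emph{First reduction.} By a metaplectic transformation, the Landau Hamiltonian $\mathcal L$ is conjugate to a harmonic oscillator in one of the two variables. Its spectrum is $\{1,3,5,\dots\}$. Let $\Pi$ be the orthogonal projector onto $\ker(\mathcal L-1)$. It preserves $\mathscr S$, and $\mathcal L-1$ is invertible on $(1-\Pi)\mathscr S$. Since $A_1$ commutes with $\Pi$, the reduced series is
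\[ \Pi A_1\Pi+h\,\Pi A_2\Pi+O(h^2). \]

\emph{Second reduction.} By \eqref{e:theta}, the function $\theta+(1-\tau^2)/(2\tau)$ has a periodic primitive $\phi$. This is the cancellation of the drift. We normalize $\phi$ by $\int\phi\,d\mathfrak m=0$. On $\Pi\mathscr S$ we have
\[ A_1=2\tau^{1/2}(D_t+\phi'D)\tau^{1/2}. \]
Replace $r$ by $\varrho=r-\phi(t)$, and multiply the series on both sides by $\tau^{-1/2}$. Its leading term becomes $2D_t$. This operator vanishes on functions independent of $t$ and is invertible on functions with zero mean in $t$.

Up to a positive factor, the leading term of the next reduced series is thus the compression of $\tau^{-1/2}\Pi A_2\Pi\tau^{-1/2}$ to functions independent of $t$. We normalize it by $\int_0^n\tau^{-1}dt$, so that averages are taken against $\mathfrak m$. There are three points to note.
\begin{itemize}
\item The term $2\tau\widehat V_t$ contributes zero, by \eqref{e:cubic}.
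\item The operator $D_t+\theta D$ has become $D_t-kD$, with $k=(1-\tau^2)/(2\tau)$. The cross term in its square contributes a multiple of $\int_0^n(k/\tau)'dt=0$.
\item We have $\widehat X^*|w|^2\widehat X+\widehat Y^*|w|^2\widehat Y=\frac12(|w|^2\mathcal L+\mathcal L|w|^2)+2$.
\end{itemize}
The leading term is therefore
\begin{equation}\label{e:osc}
\Big(\int k^2d\mathfrak m\Big)D^2+\kappa\varrho^2+\kappa\,\Pi|w|^2\Pi+c-e_0
\end{equation}
for some real constant $c$.

\emph{Third reduction.} The functions $(x+iy)^je^{-|w|^2/4}$, $j\geq0$, form an orthogonal basis of $\ker(\mathcal L-1)$. In this basis $\Pi|w|^2\Pi$ is diagonal, with eigenvalues $2j+2$. So, up to a constant, \eqref{e:osc} is a sum of two harmonic oscillators in separate variables. Choose $e_0$ so that its lowest eigenvalue is zero. This eigenvalue is simple, and the operator is invertible on the Schwartz functions orthogonal to the ground state. The reduction now gives a scalar equation
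\[ e_1+\sum_ia_i\int f_i\,d\mathfrak m-e+O(h)=0 , \]
whose coefficients are polynomial in $(a,e)$. It has a unique formal solution $e(h,a)$, with coefficients polynomial in $a$.

Going back through the reductions, we obtain a formal solution $v$, polynomial in $a$ at each order, whose leading term is non-zero and independent of $a$. Truncate $v$ and $e$ at a high order, and cut off $u$ near $\gamma$. Taylor's formula and the decay of Schwartz functions give $\|(P_{b,W}-E)u\|=O(h^{31})\|u\|$. Since $P_{b,W}$ is self-adjoint, we may replace $E$ by its real part.
\end{proof}

\subsubsection{Step 3: the eigenfunctions}

Apply Lemma~\ref{l:track} to the quadratic forms of the family \eqref{e:pert}, for which
\[ \mathsf r_i(u)=h^3\int\chi f_i|\nabla_Hu|^2d\mu . \]
Its hypotheses follow from \eqref{e:subell} and Lemma~\ref{l:quasi}. We obtain a parameter $a$ and an eigenvalue $\lambda=h^{-2}+O(1)$, all of whose normalized eigenfunctions satisfy
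\begin{equation}\label{e:hf}
\lambda^{-1}\int\chi f_i|\nabla_H\varphi|^2d\mu=\int f_i\,d\mathfrak m+O_\kappa(h).
\end{equation}

Consider the probability measure $\mathsf e=\lambda^{-1}(b|\nabla_H\varphi|^2+|T\varphi|^2)\mu$. It dominates $\mathsf e'=\lambda^{-1}\chi b|\nabla_H\varphi|^2\mu$. On the support of $\chi$ we have $b=1+O(\kappa)+O(h^3)$. So \eqref{e:hf} gives
\[ \int f_i\,d\mathsf e'=\int f_i\,d\mathfrak m+O(\kappa)+O_\kappa(h). \]
Taking $f_1=1$, we see that $\mathsf e-\mathsf e'$ has mass $O(\kappa)+O_\kappa(h)$. Finally, pairing the eigenvalue equation with $f_i\varphi$ gives $\int f_i|\varphi|^2d\mu=\int f_i\,d\mathsf e+O(h)$. Therefore
\[ \int f_i|\varphi|^2d\mu=\int f_i\,d\mathfrak m+O(\kappa)+O_\kappa(h)\qquad(1\le i\le m). \]
Choose $\kappa$ small, and then $h$ small. The errors are then less than $\delta$, we have $\lambda>\Lambda$, and $(b,W)\in\mathscr N$. Thus $(b,W)\in\mathscr X(\mathcal O,\Lambda)$. This proves Proposition~\ref{p:dense} and Theorem~\ref{t:flex}. \qed

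\appendix
\section{Pseudodifferential calculus}\label{a:pdo}

For $m\in\frac12\Z$, $\Psi^m$ denotes the classical pseudodifferential operators of order $m$ on $M$, with complete symbols $\sum_{j\ge0}b_{m-j}$. The principal symbol is denoted by $\sigma_P$. We identify functions with half-densities using $\mu$, so that subprincipal symbols are defined \cite[Section 18.1]{Ho3}.

If $a$ is homogeneous of degree $m$, then $\Op(a)$ is an operator with principal symbol $a$ and zero subprincipal symbol, chosen symmetric when $a$ is real. It is unique modulo $\Psi^{m-2}$, and $P=\Op(g^*)$ modulo $\Psi^0$. If $a'$ has degree $m'$, then
\begin{equation}\label{e:weyl}
\begin{aligned}
\Op(a)\Op(a')&=\Op(aa')+\tfrac1{2i}\Op(\{a,a'\})&&\bmod\Psi^{m+m'-2},\\
i[\Op(a),\Op(a')]&=\Op(\{a,a'\})&&\bmod\Psi^{m+m'-3}.
\end{aligned}
\end{equation}

Let $\Sigma$ be a smooth conic submanifold with vanishing ideal $\I$. For $k\le0$, $\I^k$ contains all functions. Following Sj\"ostrand \cite{Sj} and Boutet de Monvel \cite{BdM}, $\Psi^{m,k}$ is the set of operators in $\Psi^m$ such that $b_{m-j}\in\I^{k-2j}$ for all $j$. These classes do not depend on coordinates, are stable under adjoints, and satisfy
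\begin{equation}\label{e:rules}
\begin{gathered}
\Psi^{m-1,k-2}\subset\Psi^{m,k},\qquad \Psi^{m,k}\Psi^{m',k'}\subset\Psi^{m+m',k+k'},\\
[\Psi^{m,k},\Psi^{m',k'}]\subset\Psi^{m+m'-1,k+k'-2}.
\end{gathered}
\end{equation}
For $k\le4$, an operator in $\Psi^m$ belongs to $\Psi^{m,k}$ if and only if its principal symbol lies in $\I^k$ and its subprincipal symbol lies in $\I^{k-2}$.

\begin{thebibliography}{99}

\bibitem{Arn} V.~Arnaiz, Quantum limits of the Martinet sub-Laplacian. arXiv:2505.19326.

\bibitem{AR} V.~Arnaiz and G.~Rivi\`ere, Quantum limits of perturbed sub-Riemannian contact Laplacians in dimension 3. arXiv:2306.10757.

\bibitem{Ben} L.~Benedetto, Quantum ergodicity for contact metric structures. arXiv:2507.18216.

\bibitem{BdM} L.~Boutet de Monvel, Hypoelliptic operators with double characteristics and related pseudo-differential operators. \emph{Comm. Pure Appl. Math.} 27 (1974), 585--639.

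\bibitem{Cla} F.~H.~Clarke, \emph{Optimization and nonsmooth analysis}. Wiley, 1983.

\bibitem{CHT} Y.~Colin de Verdi\`ere, L.~Hillairet and E.~Tr\'elat, Spectral asymptotics for sub-Riemannian Laplacians, I: Quantum ergodicity and quantum limits in the 3-dimensional contact case. \emph{Duke Math. J.} 167 (2018), 109--174.

\bibitem{FF} C.~Fermanian Kammerer and V.~Fischer, Quantum evolution and sub-Laplacian operators on groups of Heisenberg type. \emph{J. Spectr. Theory} 11 (2021), 1313--1367.

\bibitem{Gei} H.~Geiges, \emph{An introduction to contact topology}. Cambridge University Press, 2008.

\bibitem{Ger} P.~G\'erard, Microlocal defect measures. \emph{Comm. Partial Differential Equations} 16 (1991), 1761--1794.

\bibitem{GH} S.~Gomes and A.~Hassell, Semiclassical scarring on tori in KAM Hamiltonian systems. arXiv:1811.11346.

\bibitem{Has} A.~Hassell, Ergodic billiards that are not quantum unique ergodic (with an appendix by A.~Hassell and L.~Hillairet). \emph{Ann. of Math.} 171 (2010), 605--618.

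\bibitem{Ho67} L.~H\"ormander, Hypoelliptic second order differential equations. \emph{Acta Math.} 119 (1967), 147--171.

\bibitem{Ho3} L.~H\"ormander, \emph{The analysis of linear partial differential operators III}. Springer, 1985.

\bibitem{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, second edition. Springer, 1976.

\bibitem{Let} C.~Letrouit, Quantum limits of sub-Laplacians via joint spectral calculus. arXiv:2007.00910.

\bibitem{Mor1} L.~Morin, A semiclassical Birkhoff normal form for symplectic magnetic wells. arXiv:1907.03493.

\bibitem{Mor2} L.~Morin, A semiclassical Birkhoff normal form for constant-rank magnetic fields. arXiv:2005.09386.

\bibitem{Osg} W.~F.~Osgood, A Jordan curve of positive area. \emph{Trans. Amer. Math. Soc.} 4 (1903), 107--112.

\bibitem{Ral} J.~V.~Ralston, On the construction of quasimodes associated with stable periodic orbits. \emph{Comm. Math. Phys.} 51 (1976), 219--242.

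\bibitem{Riv} G.~Rivi\`ere, Asymptotic regularity of sub-Riemannian eigenfunctions in dimension 3: the periodic case. arXiv:2311.02990.

\bibitem{RS} L.~P.~Rothschild and E.~M.~Stein, Hypoelliptic differential operators and nilpotent groups. \emph{Acta Math.} 137 (1976), 247--320.

\bibitem{Sav} N.~Savale, Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case. arXiv:1909.00409.

\bibitem{Sch} K.~Schm\"udgen, The $K$-moment problem for compact semi-algebraic sets. \emph{Math. Ann.} 289 (1991), 203--206.

\bibitem{Sj} J.~Sj\"ostrand, Parametrices for pseudodifferential operators with multiple characteristics. \emph{Ark. Mat.} 12 (1974), 85--130.

\end{thebibliography}

\end{document}
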